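\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem*{theo}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{defin}{\medskip\noindent{\sc Definition}.}{\par\medskip}
\newenvironment{nota}{\medskip\noindent{\sc Notations}.}{\par\medskip}
\newenvironment{remk}{\medskip\noindent{\sc Remark}.}{\par\medskip}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Action-angle variables for twisting dynamics without conjugate points on tori of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The phase space of a Tonelli Hamiltonian without conjugate points on $T^*\T^d$ is known to be continuously foliated by invariant Lipschitz tori. We prove, in every dimension, that smooth action-angle variables exist on a connected, open and dense set, that the foliation is absolutely continuous, and that the flow on almost every leaf is H\"older semi-conjugate to a Diophantine linear flow. We also prove that a Finsler torus without conjugate points that is close to a flat one has a geodesic flow smoothly conjugate to a flat one. The absolute continuity statement holds for the minimizing orbits of every Tonelli Hamiltonian on the torus.
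\end{abstract}
\newpage
\tableofcontents
\newpage

\section{Introduction}

Our aim is to describe the minimizing orbits of a twisting dynamics in a situation where the Lyapunov exponents give no information, and to show that action-angle variables then appear.

Let $H$ be a {\em Tonelli Hamiltonian} on $T^*\T^d=\T^d\times\R^d$: it is $C^\infty$, superlinear in $p$, and $H_{pp}$ is positive definite. We denote its flow by $(\varphi_t)$ and the projection on $\T^d$ by $\pi$. An orbit is {\em minimizing} if every piece of its lift to $\R^d$ minimizes the Lagrangian action among the curves with the same ends and the same duration. Such an orbit has no conjugate points and carries two Green bundles, the graphs of two symmetric matrices $\mathbb S\leq\mathbb U$. M.-C.~Arnaud showed in \cite{Arn} that the gap $\mathbb U-\mathbb S$ bounds the positive Lyapunov exponents of a minimizing measure from above and from below. In particular, all the exponents vanish exactly when the two bundles coincide almost everywhere. One would like to know how close to integrable the dynamics is in that case.

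The main test case is that of the Hamiltonians without conjugate points. For Riemannian metrics this is the Hopf conjecture, proved by Burago and Ivanov \cite{BI}: the metric is flat. For Tonelli Hamiltonians, Arcostanzo, Arnaud, Bolle and Zavidovique \cite{AABZ}, extending a result of Heber \cite{He}, proved that $T^*\T^d$ is continuously foliated by invariant Lipschitz Lagrangian graphs
$$\Gc_c=\{(q,\partial_qS_c(q))\},\qquad S_c(q)=c\cdot q+u_c(q),\qquad c\in\R^d,$$
where $u_c$ is $\Z^d$-periodic and $u_c(0)=0$. On $\Gc_c$ we have $H=\alpha(c)$, where $\alpha$ is Mather's function. They also proved that all the exponents vanish, that the leaves filled with periodic orbits are smooth and are accumulated by KAM tori, and that a residual set of leaves is strictly ergodic.

They asked whether such a Hamiltonian can fail to be $C^1$ integrable, and whether a leaf can carry two different rotation vectors. The first question has a well-known geometric version: is the geodesic flow of a Finsler torus without conjugate points smoothly conjugate to a flat one? See \cite{CK}, \cite{Ch} and \cite{NS}. Angle variables have been constructed under a priori regularity assumptions on the foliation (\cite{CK}, \cite{AX}, \cite{NS}), and by Arnaud and Zavidovique \cite{AZ} for the twist maps of the two-dimensional annulus, where the leaves are ordered. We make no assumption on the foliation or on the dimension.

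\begin{defin}
A class $c\in\R^d$ is {\em regular} if $\alpha$ has a second order Taylor expansion at $c$ with a positive definite Hessian, and if $\omega=\nabla\alpha(c)$ is Diophantine: there are $C,\tau>0$ such that $|n\cdot\omega|\geq C^{-1}|n|^{-\tau}$ for all $n\in\Z^d\setminus\{0\}$.
\end{defin}

These are the two hypotheses of Kolmogorov's theorem. Our first result says that they hold automatically for almost every minimizing orbit, even if other orbits have conjugate points.

\begin{thm}\label{th1}
Let $H$ be any Tonelli Hamiltonian on $T^*\T^d$ and let $m$ be the restriction of the Liouville measure to the union of the minimizing orbits. For $m$-almost every $x$, the orbit of $x$ has rotation vector $\nabla\alpha(c(x))$ for a unique class $c(x)$, and this class is regular. The image of $m$ by $x\mapsto(\pi(x),c(x))$ is absolutely continuous on $\T^d\times\R^d$.
\end{thm}

When there are no conjugate points, $m$ is the whole Liouville measure. Hence the foliation $(\Gc_c)$, which was only known to be continuous, is absolutely continuous. We can then construct the angles on almost every leaf.

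\begin{thm}\label{th2}
Assume that $H$ has no conjugate points. The leaves with a regular class fill a set of full Liouville measure. If $c_0$ is regular, then $\theta(q)=\partial_cS_c(q)_{|c=c_0}$ exists for every $q$. It defines a H\"older map from $\T^d$ onto $\T^d$, homotopic to the identity and with connected fibers, and
$$\forall x\in\Gc_{c_0},\ \forall t\in\R,\qquad \theta(\pi\varphi_tx)=\theta(\pi x)+t\nabla\alpha(c_0).$$
\end{thm}

Hence on almost every leaf, all the orbits have the same rotation vector and stay at a bounded distance from a linear motion. On a topologically large set, we obtain the full conclusion of the Arnold--Liouville theorem. We call a class {\em periodic} if its leaf is filled with periodic orbits of a same period.

\begin{thm}\label{th3}
Assume that $H$ has no conjugate points. There is a connected, open and dense set $\Omega\subset\R^d$, containing all the periodic classes, such that $S$ is $C^\infty$ on $\R^d\times\Omega$ and
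$$(q,\partial_qS_c(q))\mapsto(\partial_cS_c(q),c)$$
is a $C^\infty$ symplectic diffeomorphism from $\bigcup_{c\in\Omega}\Gc_c$ onto $\T^d\times\Omega$. It conjugates $\varphi_t$ to $(\theta,c)\mapsto(\theta+t\nabla\alpha(c),c)$.
\end{thm}

The minimum of $H$ is attained on a leaf of fixed points, so $H$ is smoothly integrable at all the energies close to its minimum. The same method answers the Finsler question near the flat metrics. Our Finsler metrics are smooth, strongly convex and reversible, and {\em flat} means invariant by translations.

\begin{thm}\label{th4}
Every flat Finsler metric on $\T^d$ has a $C^\infty$ neighborhood in which every metric without conjugate points has a geodesic flow that is $C^\infty$ conjugate to the geodesic flow of a flat Finsler metric.
\end{thm}

These results do not settle the global question. We do not prove that $\Omega=\R^d$, nor that $\Omega$ has full measure, nor that $\theta$ is injective when $c_0\notin\Omega$.

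Let us say where the arguments come from. In \cite[Section 4.1]{Arn}, the derivative of the height between two invariant Lagrangian bundles is shown to be the square of their gap. We use the nonlinear form of this identity, which compares two Lagrangian graphs. It also underlies the $L^2$ estimates of Evans and Gomes \cite{EG}. Theorem \ref{th1} is obtained by integrating it against the Liouville measure, in the spirit of \cite{BI}.

The new ingredient of Theorem \ref{th2} is topological. Any two points of the torus can be joined by $d$ arcs of periodic orbits taken in $d$ prescribed leaves, and this replaces the order available in low dimension.

Theorems \ref{th3} and \ref{th4} use an iteration of Moser's type \cite{Mo}. It has no small divisors because a torus of periodic orbits forces the resonant Fourier coefficients to be very small. This remark goes back to Poincar\'e; see \cite{ADK} for its use in billiards and \cite{LMM} for the linearized problem.

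\section{Some results about the minimizing orbits}

\begin{nota}
We denote the Lagrangian by $L$. Mather's functions $\alpha$ and $\beta$ are convex, superlinear and conjugate to each other \cite{Ma}. We put
$$D(c,\omega)=\alpha(c)+\beta(\omega)-c\cdot\omega\geq0.$$
It vanishes if and only if $\omega\in\partial\alpha(c)$, or equivalently $c\in\partial\beta(\omega)$. The lift to $\R^d$ of the projection of an orbit is denoted by $(q_t)$, and its {\em rotation vector} is $\lim_{t\to+\infty}q_t/t$ when this limit exists. The Lebesgue measure of a set $Y$ is $|Y|$.
\end{nota}

\subsection{The gap between an orbit and a Lagrangian graph}

By \cite{FS}, for every $c$ there is $u_c\in C^1(\T^d)$ such that $P_c=c+du_c$ satisfies $H(q,P_c(q))\leq\alpha(c)$ everywhere. We put $S_c(q)=c\cdot q+u_c(q)$. When $H$ has no conjugate points, we take the functions of the introduction.

\begin{defin}
The {\em gap function} of the class $c$ is
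$$E_c(q,p)=L(q,v)-P_c(q)\cdot v+\alpha(c),\qquad\text{where }v=H_p(q,p).$$
\end{defin}

\begin{lemma}\label{gap}
\begin{enumerate}
\item When $p$ and $c$ stay in a bounded set, there is $\kappa>0$ such that
$$E_c(q,p)\geq\kappa|p-P_c(q)|^2+\big(\alpha(c)-H(q,P_c(q))\big)\geq 0.$$
\item If the piece of orbit $(\varphi_sx)_{0\leq s\leq t}$ has action $\mathcal A$, then
\begin{equation}\label{basic}
\int_0^tE_c(\varphi_sx)\,ds=\mathcal A-S_c(q_t)+S_c(q_0)+t\alpha(c).
\end{equation}
\item Along a minimizing orbit with rotation vector $\omega$, the time average of $E_c$ is $D(c,\omega)$. If $D(c,\omega)=0$, this orbit has energy $\alpha(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $L(q,v)=p\cdot v-H(q,p)$, we have
$$E_c=\big(H(q,P_c)-H(q,p)-H_p(q,p)\cdot(P_c-p)\big)+\big(\alpha(c)-H(q,P_c)\big),$$
and Taylor's formula gives the first point. The second one follows from the definition.

For minimizers with bounded mean velocity, $\mathcal A/t-\beta((q_t-q_0)/t)$ tends to $0$ as $t\to\infty$ (see \cite{Ma}). Dividing (\ref{basic}) by $t$ gives the time average. If it is zero, both terms of the lower bound in the first point tend to $0$ along a sequence of times, so the energy is $\alpha(c)$.
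\end{proof}

\begin{lemma}\label{unique}
Let $P$ and $P'$ be two cohomologous continuous closed $1$-forms such that $H$ is constant on the graph of each of them. If the graph of $P$ is the support of an invariant probability measure, then $P=P'$.
\end{lemma}

\begin{proof}
Write $P-P'=du$. The graphs meet above a critical point of $u$, so they have the same energy. By strict convexity, $H_p(q,P)\cdot(P-P')\geq0$, with equality only where $P=P'$. This function is the derivative of $u\circ\pi$ along the flow on the graph of $P$. Its integral for the invariant measure is zero, so it vanishes everywhere.
\end{proof}

\subsection{Hamiltonians without conjugate points}\label{nocp}

\begin{nota}
For $k\in\Z^d$ and $T>0$, $\Per(k,T)$ is the set of the points $x$ such that $\varphi_Tx=x$ and $q_T=q_0+k$.
\end{nota}

When $H$ has no conjugate points, the following facts are proved in \cite[Sections 1 and 2]{AABZ}. The last one relies on the theorem of Burago and Ivanov.

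\begin{enumerate}
\item[(F1)] The graphs $\Gc_c$ of the forms $P_c$ are invariant, $H=\alpha(c)$ on $\Gc_c$, and $(q,c)\mapsto(q,P_c(q))$ is a homeomorphism of $\T^d\times\R^d$.
\item[(F2)] Every orbit is minimizing. For fixed $q_0$ and $t>0$, the map $p_0\mapsto q_t$ is a diffeomorphism of $\R^d$.
\item[(F3)] Each set $\Per(k,T)$ is a leaf $\Gc_a$, and this leaf is smooth.
\item[(F4)] For such a leaf, there are a constant positive definite matrix $A$ and a symplectic diffeomorphism $G$ sending the zero section onto $\Gc_a$ such that
$$\pi\circ G^{-1}\circ\varphi_T\circ G(q,p)=q+TAp+O(|p|^2).$$
The map $G$ is the cotangent lift of a diffeomorphism isotopic to the identity, followed by the vertical translation by $P_a$.
\end{enumerate}

The function $E_c$ vanishes exactly on $\Gc_c$. If $c\in\partial\beta(\omega)$, a Mather measure with rotation vector $\omega$ gives $E_c$ the integral $D(c,\omega)=0$, so it is carried by $\Gc_c$. As the leaves are disjoint, $\partial\beta(\omega)$ is a single point. Hence $\beta$ is $C^1$ and $\nabla\beta$ is continuous and onto.

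The class of $\Per(k,T)$ is $\nabla\beta(k/T)$, and the vectors $k/T$ form a dense union of lines through $0$. We deduce that {\em the set of the periodic classes is connected and dense}.

\section{The Liouville measure of the minimizing orbits}

In this section, conjugate points are allowed. We use Minty's parametrization of the graph of $\partial\alpha$ (see \cite{AA}). Every $y\in\R^d$ can be written in a unique way as
$$y=\mathbf c(y)+\mathbf w(y)\qquad\text{with}\qquad\mathbf w(y)\in\partial\alpha(\mathbf c(y)).$$
The maps $\mathbf c$ and $\mathbf w$ are $1$-Lipschitz and are gradients of convex functions. The definition of $D$ gives
\begin{equation}\label{minty}
D(\mathbf c(y),\mathbf w(y'))+D(\mathbf c(y'),\mathbf w(y))=(\mathbf c(y)-\mathbf c(y'))\cdot(\mathbf w(y)-\mathbf w(y')).
\end{equation}
The right-hand side is at most $|y-y'|^2/4$.

\begin{theo}[Theorem \ref{th1}]
For $m$-almost every $x$, the rotation vector of $x$ is $\nabla\alpha(c(x))$ for a unique class $c(x)$, which is regular. The image of $m$ by $(\pi,c)$ is absolutely continuous.
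\end{theo}

\begin{proof}
By Birkhoff's theorem on the energy sublevels, $m$-almost every $x$ has a rotation vector $\omega(x)$. Let $c(x)$ be the element of least norm of $\partial\beta(\omega(x))$, and let $y(x)=c(x)+\omega(x)$. These functions are invariant by the flow. By Lemma \ref{gap}, $H(x)=\alpha(c(x))$. Hence $x$ stays in a compact set when $y(x)$ is bounded, and the image $\nu$ of $m$ by $y$ is locally finite. We work in a fixed large ball of the $y$-space, on which the constants may depend.

\smallskip
{\em The basic inequality.} Let $B$ be a non-empty Borel set, and let $\delta>0$ be an upper bound of (\ref{minty}) for $y,y'\in B$. Fix $y_0\in B$, and put $c_0=\mathbf c(y_0)$ and $X=y^{-1}(B)$. As $X$ is invariant, Lemma \ref{gap} and Birkhoff's theorem give
$$\int_XE_{c_0}\,dm=\int_XD(c_0,\omega(x))\,dm\leq\delta\,\nu(B).$$
For $\Lambda>0$, the part of $X$ where $E_{c_0}\geq\Lambda\delta$ has measure at most $\nu(B)/\Lambda$. The other part meets each fiber inside a ball of radius $(\Lambda\delta/\kappa)^{1/2}$. Hence, for every Borel set $Y\subset\T^d$,
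\begin{equation}\label{cheb}
m(X\cap\pi^{-1}Y)\leq\frac{\nu(B)}{\Lambda}+C(\Lambda\delta)^{d/2}|Y|.
\end{equation}
With $Y=\T^d$ and $\Lambda=2$, we obtain
\begin{equation}\label{small}
\nu(B)\leq C\delta^{d/2}.
\end{equation}
For a ball of radius $r$ we can take $\delta=r^2$. So $\nu$ has a locally bounded density $g$.

\smallskip
{\em Non-degeneracy.} Let $y_0$ be a point of differentiability of $\mathbf c$. The matrix $Q=D\mathbf c(y_0)$ is symmetric, $0\leq Q\leq\Id$, and $D\mathbf w(y_0)=\Id-Q$. For $y,y'\in B(y_0,r)$, the quantity (\ref{minty}) is equal to
$$Q(\Id-Q)(y-y')\cdot(y-y')+o(r^2).$$
Assume that $Q(\Id-Q)$ has a non-zero vector $e$ in its kernel, and fix $\eps\in(0,1)$. We cut $B(y_0,r)$ into at most $C\eps^{1-d}$ pieces by cylinders of direction $e$ whose cross sections have diameter $\eps r$. For $r$ small, (\ref{small}) applies to each piece with $\delta=2\eps^2r^2$. This gives $\nu(B(y_0,r))\leq C\eps r^d$. As $\eps$ is arbitrary, $\nu$ has density $0$ at $y_0$.

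Therefore $D\mathbf c$ and $D\mathbf w$ are invertible $\nu$-almost everywhere. By the area formula, the images of $m$ by $c$ and by $\omega$ are absolutely continuous. In particular $\omega(x)$ is Diophantine for almost every $x$. By Alexandrov's theorem (see \cite{AA}), for almost every $x$ the map $\partial\alpha$ is single-valued and differentiable at $c(x)$, and so is $\partial\beta$ at $\omega(x)$. These two maps are inverse to each other, so their derivatives are invertible. Hence $c(x)$ is regular, and it is the only class associated with $\omega(x)$.

\smallskip
{\em Absolute continuity.} We disintegrate $m=\int\mu_y\,d\nu(y)$. By the differentiation theorem, for $\nu$-almost every $y_0$ the ratio $\nu(B(y_0,r))/|B(y_0,r)|$ tends to $g(y_0)>0$, and the $\nu$-average of $\pi_*\mu_y$ on $B(y_0,r)$ tends weakly to $\pi_*\mu_{y_0}$. Let us divide (\ref{cheb}) by $\nu(B(y_0,r))$ and let $r$ tend to $0$. For every open set $Y$ and every $\Lambda>0$, we obtain
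$$\pi_*\mu_{y_0}(Y)\leq\frac1\Lambda+\frac{C\Lambda^{d/2}}{g(y_0)}|Y|.$$
So $\pi_*\mu_{y_0}$ is absolutely continuous. On a set of full measure $y$ and $c$ determine each other, and the law of $c$ is absolutely continuous. This proves the last assertion.
\end{proof}

\section{Angle variables on almost every leaf}

In this section, $H$ has no conjugate points.

\subsection{Joining two points by periodic orbits}

A priori, $S_c(q)$ is only continuous in $c$. The next proposition bounds its distance to the affine functions of $c$, uniformly in $q$ and in terms of $\alpha$ alone.

\begin{prop}\label{key}
Let $k_1,\dots,k_d\in\Z^d$ be linearly independent and let $T_1,\dots,T_d>0$. For every $q\in\R^d$ there is an affine function $\ell$ such that
$$\forall c\in\R^d,\qquad|S_c(q)-\ell(c)|\leq\sum_{i=1}^dT_i\,D(c,k_i/T_i).$$
\end{prop}

\begin{proof}
Let $(g^i_t)$ be the flow of $\R^d$ obtained by projecting and lifting the flow on the graph $\Per(k_i,T_i)$. It commutes with the integer translations, and $g^i_{T_i}$ is the translation by $k_i$. Hence the map
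$$\Gamma(t_1,\dots,t_d)=g^d_{t_d}\circ\dots\circ g^1_{t_1}(0)$$
is increased by $k_i$ when $t_i$ is increased by $T_i$. It induces a continuous map from $\prod_i\R/T_i\Z$ to $\T^d$ of degree $\det(k_1,\dots,k_d)\neq0$, which is therefore onto. So there are $t_i\in[0,T_i]$ and $n\in\Z^d$ such that $\Gamma(t_1,\dots,t_d)=q+n$.

We have joined $0$ to $q+n$ by $d$ arcs of periodic orbits, and these arcs do not depend on $c$. Let $\mathcal A$ be their total action and let $e_i(c)$ be the integral of $E_c$ along the $i$-th arc. As $E_c\geq0$, $e_i(c)$ lies between $0$ and the integral over a whole period, which is $T_iD(c,k_i/T_i)$. Adding the identities (\ref{basic}), we find
$$S_c(q)=\mathcal A-c\cdot n+\sum_{i=1}^d\big(t_i\alpha(c)-e_i(c)\big).$$
The difference $\alpha(c)-D(c,k_i/T_i)$ is affine in $c$. Hence, up to an affine function, $S_c(q)$ is equal to $\sum_i\big(t_iD(c,k_i/T_i)-e_i(c)\big)$. The $i$-th term is the difference of two numbers of $[0,T_iD(c,k_i/T_i)]$.
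\end{proof}

We will apply this to integer vectors that are very close to the line $\R\omega$.

\begin{lemma}\label{lattice}
If $\omega$ is Diophantine, there is $\eta>0$ such that, for every large $T$, there are linearly independent $k_1,\dots,k_d\in\Z^d$ and $T_1,\dots,T_d\in[T,2T]$ with $|k_i-T_i\omega|\leq T^{-\eta}$.
\end{lemma}

\begin{proof}
Let $\eta=1/(\tau+d+1)$ and $\delta=T^{-\eta}/3$. Let $\chi\geq0$ be smooth, with integral $1$ and support in the unit ball, and let $\chi_\delta$ be the periodization of $\delta^{-d}\chi(\cdot/\delta)$. Using its Fourier series we obtain, uniformly in $w\in\R^d$,
$$\Big|\frac1T\int_T^{2T}\chi_\delta(w+t\omega)\,dt-1\Big|\leq\frac CT\sum_{n\neq0}|n|^\tau|\hat\chi(\delta n)|\leq\frac{C}{T\delta^{\tau+d}}.$$
This is less than $1$ for $T$ large. So for every $w$ there are $t\in[T,2T]$ and $k\in\Z^d$ with $|w+t\omega-k|\leq\delta$.

Given a linear hyperplane, choose a unit normal $e$ with $e\cdot\omega\geq0$ and take $w=2\delta e$. Then $|k-t\omega|\leq3\delta$ and $e\cdot k\geq\delta$. Hence the integer vectors within $3\delta$ of $[T,2T]\omega$ are contained in no hyperplane.
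\end{proof}

\subsection{The semi-conjugacy}

\begin{theo}[Theorem \ref{th2}]
The regular leaves fill a set of full measure. If $c_0$ is regular, $\theta=\partial_cS_{c|c=c_0}$ exists everywhere, is H\"older, is homotopic to the identity, has connected fibers and semi-conjugates the flow on $\Gc_{c_0}$ to the linear flow of vector $\omega=\nabla\alpha(c_0)$.
\end{theo}

\begin{proof}
If $x\in\Gc_c$ has a rotation vector $\omega(x)$, then $D(c,\omega(x))=0$ by Lemma \ref{gap}, so $c(x)=c$. The first assertion then follows from (F2) and Theorem \ref{th1}.

\smallskip
{\em Differentiability.} Let $A$ be the Hessian of $\alpha$ at $c_0$. We have
$$D(c,\omega)=\tfrac12A(c-c_0)\cdot(c-c_0)+o(|c-c_0|^2).$$
As $A$ is positive definite, convex duality gives $D(c_0,w)\leq C|w-\omega|^2$ for $w$ near $\omega$. Hence, near $(c_0,\omega)$,
$$D(c,w)=D(c,\omega)+D(c_0,w)-(c-c_0)\cdot(w-\omega)\leq C\big(|c-c_0|^2+|w-\omega|^2\big).$$

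For $h>0$ small, we apply Lemma \ref{lattice} with $T=h^{-1/(1+\eta)}$, so that $|k_i/T_i-\omega|\leq h$. Put $\gamma=\eta/(1+\eta)$. For every $q$, Proposition \ref{key} gives an affine function $\ell_{q,h}$ such that
$$|S_c(q)-\ell_{q,h}(c)|\leq CTh^2=Ch^{1+\gamma}\qquad\text{for }|c-c_0|\leq h.$$
The gradients of $\ell_{q,h}$ and $\ell_{q,h/2}$ then differ by at most $Ch^\gamma$. So along $h=2^{-j}$ they converge to a vector $\theta(q)$, with an error $O(h^\gamma)$. We deduce that, for $c$ near $c_0$ and uniformly in $q\in\R^d$,
\begin{equation}\label{diff}
S_c(q)=S_{c_0}(q)+\theta(q)\cdot(c-c_0)+O(|c-c_0|^{1+\gamma}).
\end{equation}

As $S_c(q+n)=S_c(q)+c\cdot n$ for $n\in\Z^d$, we have $\theta(q+n)=\theta(q)+n$. The functions $S_c$ are uniformly Lipschitz for $c$ near $c_0$. Using (\ref{diff}) for $|c-c_0|=h$, we get
$$|\theta(q)-\theta(q')|\leq C\big(h^{-1}|q-q'|+h^\gamma\big).$$
The choice $h=|q-q'|^{1/(1+\gamma)}$ shows that $\theta$ is H\"older. It induces a map of $\T^d$ that is homotopic to the identity, hence onto.

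\smallskip
{\em Semi-conjugacy.} Along an orbit of $\Gc_{c_0}$, the left-hand side of (\ref{basic}) is non-negative for all $c$ and vanishes for $c=c_0$. So the derivative of the right-hand side at $c_0$ is zero. This means that $\theta(q_t)=\theta(q_0)+t\omega$.

\smallskip
{\em Connectedness of the fibers.} We first show that $\theta$ is a limit of homeomorphisms. For $T\geq1$, choose $k_T\in\Z^d$ with $|k_T-T\omega|\leq\sqrt d$. Let $c_T(q)$ be the class of the orbit that goes from $0$ to $q+k_T$ in time $T$. By (F1) and (F2), $c_T$ is a homeomorphism of $\R^d$. By (\ref{basic}), $c_T(q)$ minimizes
$$W(c)=T\alpha(c)-k_T\cdot c-S_c(q).$$

Let $q$ stay in a compact set. Minimizers with bounded mean velocity have bounded energy, so $c_T(q)$ is bounded. The inequality $W(c_T(q))\leq W(c_0)$ then gives $D(c_T(q),\omega)=O(1/T)$, and $c_T(q)$ tends uniformly to $c_0$.

Write $c=c_0+z/T$ and $b=\theta(q)+k_T-T\omega$. By (\ref{diff}),
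$$T\big(W(c)-W(c_0)\big)=T^2D(c,\omega)-b\cdot z+O(|z|\,|c-c_0|^\gamma).$$
As $A$ is positive definite, the minimizing $z$ is bounded. For bounded $z$, the right-hand side is $\frac12Az\cdot z-b\cdot z+o(1)$, so the minimizer satisfies $Az=b+o(1)$. Therefore the homeomorphisms
$$\theta_T(q)=TA(c_T(q)-c_0)+T\omega-k_T$$
converge to $\theta$ uniformly on the compact sets.

Now fix $w\in\R^d$ and put $Z_\eps=\{q;\ |\theta(q)-w|\leq\eps\}$. These sets are compact because $\theta-\Id$ is bounded. For $\eps>0$, take a closed ball $B$ containing $Z_{2\eps}$ in its interior, and $T$ such that $|\theta_T-\theta|<\eps$ on $B$. The set $\{|\theta_T-w|\leq\eps\}$ is connected, contains $Z_0$ and does not meet $\partial B$. So it is contained in $B$, hence in $Z_{2\eps}$. Every neighborhood of the compact set $Z_0$ thus contains a connected set containing $Z_0$, and $Z_0$ is connected. The fibers in $\T^d$ are the projections of these sets.
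\end{proof}

\section{Smooth action-angle variables}

\subsection{A local rigidity result}

\begin{defin}
A Hamiltonian defined on an open subset of $\T^d\times\R^d$ has {\em property (P)} if, for all $k$ and $T$, the set $\Per(k,T)$ is empty or is a $d$-dimensional submanifold. Only the periodic orbits contained in the open subset are counted.
\end{defin}

By (F3), a Tonelli Hamiltonian without conjugate points has property (P). This property is preserved by restriction to an open set, by symplectic changes of coordinates homotopic to the identity, and by linear rescalings of $p$ and of the time.

\begin{nota}
The ball of $\R^d$ of center $0$ and radius $\rho$ is $B_\rho$, and $\|\cdot\|_r$ is the $C^r$ norm of a function on its domain. We fix a positive definite matrix $A$ and we consider smooth Hamiltonians
\begin{equation}\label{form}
K(q,p)=b\cdot p+\tfrac12Ap\cdot p+F(q,p)
\end{equation}
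on $\T^d\times\overline B_\rho$, with $1\leq\rho\leq2$. We write $F=f+R$, where $f(p)$ is the mean of $F$ in $q$. The constants $C$ and $C_r$ depend on $d$, $A$ and $r$, but {\em not on $b\in\R^d$}.
\end{nota}

\begin{prop}\label{local}
Let $\zeta>0$. There are an integer $s$ and $\zeta'>0$, independent of $b$, with the following property. If $K$ has property (P) on $\T^d\times B_2$ and $\|F\|_s\leq\zeta'$, there is a $C^\infty$ exact symplectic diffeomorphism $\Phi$ of $\T^d\times\R^d$ such that $\|\Phi-\Id\|_1\leq\zeta$ and, on $\T^d\times B_1$,
$$K\circ\Phi(q,p)=b\cdot p+\tfrac12Ap\cdot p+f_\infty(p),\qquad\|f_\infty\|_2\leq\zeta.$$
\end{prop}

We use the usual smoothing operators $g\mapsto g_N$. We extend $g$ in the variable $p$ by a linear operator that is bounded for every $C^r$ norm. We then convolve at the scale $1/N$ with a kernel whose Fourier transform is supported in the unit ball and is equal to $1$ near $0$. The function $g_N$ is defined on $\T^d\times\R^d$ and has only Fourier modes $|n|\leq N$ in $q$. The operation commutes with the mean in $q$, and for $l\leq r$,
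$$\|g_N\|_r\leq C_rN^{r-l}\|g\|_l,\qquad\|g-g_N\|_l\leq C_rN^{l-r}\|g\|_r.$$

Here is one step of the iteration. We put $M=72(d+4)$.

\begin{lemma}\label{step}
There are $\delta_*>0$ and $N_*$ such that the following holds. Assume that $K$ has property (P) on $\T^d\times B_\rho$, that $N\geq N_*$, $0<\eps\leq N^{-M}$, and
$$\|F\|_2\leq\delta_*,\qquad\|R\|_2\leq\eps,\qquad\|F-F_N\|_2\leq\eps^{3/2}.$$
Then there is an exact symplectic diffeomorphism $\Phi$ of $\T^d\times\R^d$ with
$$\|\Phi-\Id\|_r\leq C_rN^{r+d+2}\eps,$$
which sends $\T^d\times\overline B_{\rho-1/N}$ into $\T^d\times B_\rho$. On this smaller domain, $K\circ\Phi$ has the form (\ref{form}) with a function $F^+=f^++R^+$ such that
$$\|R^+\|_2\leq\eps^{10/9},\qquad\|F^+-F\|_2\leq C\eps,\qquad\|F^+\|_r\leq C_r(\|F\|_r+N^r).$$
\end{lemma}

\begin{proof}
We put $\sigma=1/N$ and $T=\eps^{-1/4}$. We write $g\prec\lambda$ if $\|g\|_r\leq C_rN^r\lambda$ for all $r\geq0$. Such a bound is preserved when $g$ is composed with a map whose differential is $\prec1$.

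We split $K=h(p)+R'$, where
$$h=b\cdot p+\tfrac12Ap\cdot p+f_N,\qquad R'=R_N+(F-F_N),\qquad\|R'\|_2\leq C\eps.$$
The frequency map $\varpi=\nabla h$ satisfies $D\varpi=A+O(\delta_*)$ on $\R^d$. For $\delta_*$ small it is a diffeomorphism of $\R^d$, and $D\varpi\prec1$, $D(\varpi^{-1})\prec1$. We denote the Fourier coefficients of $R_N$ by $r_n(p)$, $0<|n|\leq N$.

\smallskip
{\em A graph of periodic points.} Let $k\in\Z^d$ be such that $p_*=\varpi^{-1}(k/T)$ is in $B_{\rho-\sigma/8}$. An orbit of $K$ starting at $(q,p)$ with $|p-p_*|\leq\sigma/16$ satisfies, for $0\leq t\leq T$,
\begin{equation}\label{orbit}
p_t=p+O(T\eps),\qquad q_t=q+t\varpi(p)+O(T^2\eps).
\end{equation}
In particular it stays in the domain. The linearized equations are
$$\delta\dot q=D\varpi(p_t)\delta p+O(\eps)(|\delta q|+|\delta p|),\qquad\delta\dot p=O(\eps)(|\delta q|+|\delta p|).$$
As $T^2\eps=\eps^{1/2}$ is small, they give $T^{-1}\partial q_T/\partial p=A+O(\delta_*+T^2\eps)$. Hence for each $q$ the equation $q_T=q+k$ has a unique solution $p(q)$ in the ball $|p-p_*|\leq\sigma/16$. This solution is smooth in $q$, and $p(q)=p_*+O(T\eps)$.

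The time $T$ map is exact symplectic, so $(p_T-p(q))\cdot dq$ is an exact $1$-form on $\T^d$ and vanishes somewhere (this is the classical argument of Birkhoff and Lewis). Thus the graph of $p(\cdot)$ meets $\Per(k,T)$, and the intersection is closed in the graph. It is also open: near one of its points, $\Per(k,T)$ is a $d$-dimensional submanifold by (P), and it is contained in the graph by uniqueness of $p(q)$. So the whole graph is contained in $\Per(k,T)$.

\smallskip
{\em The resonant coefficients.} Along each of these periodic orbits we have $\int_0^T\partial_qR'(q_t,p_t)\,dt=0$. With (\ref{orbit}), we obtain for every $q$
$$\frac1T\int_0^T\partial_qR'(q+tk/T,p_*)\,dt=O(T^2\eps^2)=O(\eps^{3/2}).$$
Taking Fourier coefficients in $q$, we find $r_n(p_*)=O(\eps^{3/2})$ whenever $n\cdot k=0$.

Now let $0<|n|\leq N$ and let $p\in B_{\rho-\sigma/4}$ satisfy $n\cdot\varpi(p)=0$. The hyperplane $n^\perp$ is spanned by the integer vectors $n_je_i-n_ie_j$, whose lengths are at most $N$. So there is $k\in\Z^d\cap n^\perp$ with $|k/T-\varpi(p)|\leq CN/T$. The corresponding $p_*$ satisfies $|p_*-p|\leq CN/T<\sigma/8$. As $r_n$ is $C\eps$-Lipschitz, we have proved that
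\begin{equation}\label{res}
|r_n(p)|\leq CN\eps^{5/4}\qquad\text{if }p\in B_{\rho-\sigma/4}\text{ and }n\cdot\varpi(p)=0.
\end{equation}

\smallskip
{\em The cohomological equation.} Let $\chi(p)\prec1$ be a cut-off function, equal to $1$ on $B_{\rho-\sigma/2}$ and supported in $B_{\rho-\sigma/4}$. Put $g_n=(\chi r_n)\circ\varpi^{-1}\prec\eps$, and let $\Pi_n$ be the orthogonal projection on $n^\perp$. Then
$$g_n(w)=g_n(\Pi_nw)+(n\cdot w)\gamma_n(w),$$
where
$$\gamma_n(w)=\frac1{|n|^2}\int_0^1n\cdot\nabla g_n\big(\Pi_nw+t(w-\Pi_nw)\big)\,dt\prec N\eps.$$
We define two real functions by
$$\psi=-\sum_{0<|n|\leq N}\frac{\gamma_n(\varpi(p))}{2\pi i}e^{2\pi in\cdot q},\qquad Z=\sum_{0<|n|\leq N}g_n(\Pi_n\varpi(p))e^{2\pi in\cdot q}.$$
They satisfy
$$\varpi\cdot\partial_q\psi+\chi R_N=Z,\qquad\psi\prec N^{d+1}\eps,\qquad Z\prec N^d\eps.$$
By (\ref{res}), $\|Z\|_0\leq CN^{d+1}\eps^{5/4}$. By interpolation,
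$$\|Z\|_2\leq C\|Z\|_0^{1/2}\|Z\|_4^{1/2}\leq CN^{d+3}\eps^{9/8}.$$

\smallskip
{\em The change of coordinates.} We define $\Phi(Q,P)=(q,p)$ by
$$p=P+\partial_q\psi(q,P),\qquad Q=q+\partial_P\psi(q,P).$$
As $N^{d+4}\eps$ is small, $\Phi$ is an exact symplectic diffeomorphism with $\Phi-\Id\prec N^{d+2}\eps$. It is $C^2$ close to the identity and moves the points by less than $\sigma/2$. For $P\in\overline B_{\rho-\sigma}$ we obtain
$$K\circ\Phi=h(P)+Z(q,P)+U+(F-F_N)\circ\Phi,$$
where
$$U=\big(h(p)-h(P)-\varpi(P)\cdot(p-P)\big)+\big(R_N(q,p)-R_N(q,P)\big).$$
The vector $b$ does not appear in $U$, and Taylor's formula gives $U\prec N^{2d+4}\eps^2$. Hence
$$\|F^+-f_N\|_2\leq C\big(N^{d+3}\eps^{9/8}+N^{2d+6}\eps^2+\eps^{3/2}\big).$$
As $\frac98-\frac{10}9=\frac1{72}$ and $\eps^{1/72}\leq N^{-d-4}$, this is at most $\frac12\eps^{10/9}$ if $N_*$ is large. The first two estimates follow. The third one follows from the bounds on $f_N$, $Z$ and $U$, and from the standard inequality
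$$\|g\circ\Phi\|_r\leq C_r\big(\|g\|_r+\|g\|_1\|\Phi-\Id\|_r\big)$$
applied to $g=F-F_N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Let $N_0$ be large, $N_{j+1}=N_j^{11/10}$, $\rho_0=2$ and $\rho_{j+1}=\rho_j-1/N_j$. Then $\rho_j\geq3/2$ for all $j$. Starting from $F^{(0)}=F$, we apply Lemma \ref{step} to $F^{(j)}=f^{(j)}+R^{(j)}$ with the parameters $N_j$ and
$$\eps_j=\max\big(\|R^{(j)}\|_2,\ \xi_j^{2/3}\big),\qquad\text{where }\xi_j=\|F^{(j)}-(F^{(j)})_{N_j}\|_2.$$
This gives $\Phi_j$ and $F^{(j+1)}$, and property (P) is preserved. If $\eps_j=0$, we stop.

Let us check that the lemma applies at each step. If the first $j$ steps have been done, the last estimate of the lemma gives by induction
$$\|F^{(j)}\|_r\leq(2C_r)^j\big(\|F\|_r+N_j^{10r/11}\big).$$
Therefore, for all $r\geq2$,
\begin{equation}\label{tail}
\xi_j\leq C'_r(2C_r)^j(1+\|F\|_r)N_j^{2-r/11}.
\end{equation}
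Fix $s$ with $s/11\geq3+3M/2$. Take $N_0$ so large that $2C'_s(2C_s)^j\leq N_j$ for all $j$, and put $\zeta'=N_0^{-M}/2$. Then $\xi_j^{2/3}\leq N_j^{-M}$ and $\eps_0\leq N_0^{-M}$. Moreover,
\begin{equation}\label{rec}
\eps_{j+1}\leq\max\big(\eps_j^{10/9},\ \xi_{j+1}^{2/3}\big).
\end{equation}
As $\frac{10}9>\frac{11}{10}$, we obtain $\eps_j\leq N_j^{-M}$ by induction. Finally, $\|F^{(j)}\|_2\leq\zeta'+C\sum_iN_i^{-M}$, which is less than $\delta_*$ and $\zeta$ for $N_0$ large. So the iteration is well defined.

It remains to prove the convergence in the $C^\infty$ topology. Write $\eps_j=N_j^{-x_j}$ and $\xi_j^{2/3}=N_j^{-y_j}$. As (\ref{tail}) holds for every $r$, $y_j$ tends to $+\infty$. By (\ref{rec}), $x_{j+1}\geq\min(\frac{100}{99}x_j,y_{j+1})$, and $x_j\geq M$. Hence $x_j$ tends to $+\infty$, and $\sum_j\|\Phi_j-\Id\|_r$ is finite for every $r$.

The compositions $\Phi_0\circ\dots\circ\Phi_j$ therefore converge in every $C^r$ norm to an exact symplectic map $\Phi$. For $N_0$ large, $\Phi$ is as $C^1$ close to the identity as we want, so it is a diffeomorphism. As $R^{(j)}$ tends to $0$, $K\circ\Phi$ does not depend on $q$ on $\T^d\times B_1$.
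\end{proof}

\subsection{Tonelli Hamiltonians}

\begin{theo}[Theorem \ref{th3}]
If $H$ has no conjugate points, $S$ generates $C^\infty$ action-angle variables above a connected, open and dense set $\Omega$ that contains all the periodic classes.
\end{theo}

\begin{proof}
Let $\Omega$ be the set of the classes having a neighborhood $V$ such that $S$ is $C^\infty$ on $\R^d\times V$ with $\partial_q\partial_cS$ invertible. It is open. For $c\in\Omega$, the map $q\mapsto\partial_cS_c(q)$ is a local diffeomorphism that commutes with the integer translations, so it induces a diffeomorphism of $\T^d$. With (F1), we deduce that $S$ generates a symplectic diffeomorphism from $\bigcup_{c\in\Omega}\Gc_c$ onto $\T^d\times\Omega$, which transforms $H$ into $\alpha(c)$.

We saw in subsection \ref{nocp} that the periodic classes form a connected and dense set. It is then enough to prove that they belong to $\Omega$.

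Let $\Gc_a=\Per(k,T)$ and $\omega=k/T$, and let us use the coordinates given by (F4). Along the zero section,
$$D\varphi_T=\begin{pmatrix}\Id&TA\\0&\Id\end{pmatrix}.$$
Let $(g_t)$ be the flow on the zero section. As $\varphi_t$ commutes with $\varphi_T$, we have $Dg_t\,A\,{}^t\!Dg_t=A$. So $(g_t)$ is a flow of isometries of a flat torus, and $g_t(q)=q+t\omega$. Hence
$$H\circ G(q,p)=\alpha(a)+\omega\cdot p+\tfrac12B(q)p\cdot p+O(|p|^3).$$
The linearized equations show that the mean of $B$ along each orbit of $(g_t)$ is $A$. Therefore the matrix
$$W(q)=\frac1T\int_0^Tt\,\big(B(q+t\omega)-A\big)\,dt$$
satisfies $\omega\cdot\partial_qW=B-A$. Let $\Theta(Q,P)=(q,p)$ be the exact symplectic map defined near the zero section by
$$p=P-\tfrac12\partial_q\big(W(q)P\cdot P\big),\qquad Q=q-W(q)P.$$
Then $H'=H\circ G\circ\Theta$ is equal to $\alpha(a)+\omega\cdot P+\frac12AP\cdot P+O(|P|^3)$.

For $\lambda>0$ small, we consider on $\T^d\times\overline B_2$ the Hamiltonian
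$$K_\lambda(q,p)=\lambda^{-2}\big(H'(q,\lambda p)-\alpha(a)\big)=\lambda^{-1}\omega\cdot p+\tfrac12Ap\cdot p+F_\lambda(q,p).$$
Its flow is the flow of $H'$ up to rescalings of $p$ and of the time, so it has property (P). Moreover $\|F_\lambda\|_s=O(\lambda)$. The vector $b=\omega/\lambda$ may be large, but Proposition \ref{local} is uniform in $b$. It therefore applies for $\lambda$ small.

In the rescaled coordinates, $\Phi$ and $\Theta$ are $C^1$ close to the identity, and $G$ sends graphs to graphs. So the tori $\Phi(\T^d\times\{p\})$, $p\in B_1$, give a smooth foliation of an open subset of $T^*\T^d$ by invariant Lagrangian graphs. By exactness their classes are $c=a+\lambda p$. On each of them $H$ is constant, and the flow is conjugate to a linear flow, so it preserves a measure with full support. By Lemma \ref{unique}, these graphs are the leaves $\Gc_c$. Hence $P_c(q)$ is smooth in $(q,c)$ and $\partial_cP_c$ is invertible for $c$ near $a$. This means that $a\in\Omega$.
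\end{proof}

\subsection{Finsler metrics}

\begin{theo}[Theorem \ref{th4}]
A Finsler metric without conjugate points that is close enough to a given flat one has a geodesic flow that is $C^\infty$ conjugate to a flat one.
\end{theo}

\begin{proof}
Let $H(q,p)$ and $H_0(p)$ be half the squares of the dual norms of the two metrics. They are strictly convex in $p$, homogeneous of degree $2$, and smooth for $p\neq0$.

As there are no conjugate points, the exponential maps of the lifted metric are diffeomorphisms outside the origin. In particular there is no contractible closed geodesic. By Busemann's theorem (\cite[\S32]{Bu}, see also \cite{CK}), for $k\neq0$ the geodesic from $q$ to $q+k$ projects to a closed geodesic. So $\Per(k,T)$ is a smooth graph, and $H$ has property (P) on $\{p\neq0\}$.

Let $|p_0|=1$ and $A=D^2H_0(p_0)$. Fix a small $\zeta$, and let $s$ and $\zeta'$ be given by Proposition \ref{local}. For a small $\lambda$, the function $\lambda^{-2}(H_0(p_0+\lambda p)-H_0(p_0))$ has the form (\ref{form}) with $\|F\|_s\leq\zeta'/2$. If $H$ is close to $H_0$, the proposition then applies to $\lambda^{-2}(H(q,p_0+\lambda p)-H_0(p_0))$.

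It gives a smooth family of closed forms $P_c$ of class $c$, for $|c-p_0|<\lambda$, with $|P_c-c|\leq\lambda\zeta$ and $\partial_cP_c$ invertible. The graph of $P_c$ is the support of an invariant probability measure. On this graph $H$ is equal to a constant $\alpha(c)$, and $D^2\alpha$ is positive definite.

Finitely many of these balls cover the unit sphere, and this determines the neighborhood of the flat metric. For $t>0$, the form $tP_c$ has class $tc$, and its graph is again an invariant support on which $H$ is constant. The proof of Lemma \ref{unique} applies to $H$ without change. So the local families and their multiples fit together into one smooth family $(P_c)_{c\neq0}$ that is homogeneous of degree $1$.

For each $q$, the map $c\mapsto P_c(q)$ is a homogeneous local diffeomorphism of $\R^d\setminus\{0\}$ that is close to the identity on the unit sphere, hence a diffeomorphism. As in the previous proof, the primitive $S_c(q)=\int_0^qP_c$ generates a symplectic diffeomorphism of $\T^d\times(\R^d\setminus\{0\})$ that transforms $H$ into $\alpha(c)$. The function $\alpha$ is positive, homogeneous of degree $2$ and has a positive definite Hessian. It is even, since $P_{-c}=-P_c$ by reversibility and uniqueness. So it is the Hamiltonian of a flat Finsler metric, and the restriction of the diffeomorphism to $\{H=\frac12\}$ is the required conjugacy.
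\end{proof}

\end{document}
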